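\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Kn}{\mathcal{K}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Monotonicity for asymmetric unimodal maps]{Monotonicity of entropy for asymmetric unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37E05; Secondary 37B40}

\begin{abstract}
We prove that the kneading invariant and the topological entropy are monotone in the unimodal power-law families with arbitrary real exponents $\alpha,\beta\geq1$ on the two sides of the turning point. This answers a question of Kozlovski and van Strien, and removes the restrictions on exponents and combinatorics from a theorem of Levin, Shen and van Strien. The result comes from a general criterion for positive transversality in the families $f+a$ and $af$, where $f$ is concave. The criterion is a condition on the Schwarzian derivative of each inverse branch separately, and requires neither symmetry nor analyticity.
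\end{abstract}

\maketitle

\section{Introduction}

It has been known since the 1980s that the kneading invariant, and with it the topological entropy, is a monotone function of the parameter in the real quadratic family \cite{MT}, \cite{Do}, \cite{Ts}. The classical proofs use the holomorphic extension of the map. They apply to $a-|x|^\ell$ when $\ell$ is an even integer, and Levin, Shen and van Strien have carried the method over to several classes of maps that are only locally holomorphic \cite{LSS}. A real-variable approach to the quadratic family was presented in \cite{AG}. The family $a-|x|^\ell$ with an arbitrary real exponent $\ell>1$ has been treated very recently in \cite{BR} and \cite{P}, the second of these papers also establishing density of hyperbolicity. On the other hand, the examples in \cite{Zd}, \cite{NY}, \cite{Br} show that neither concavity nor a negative Schwarzian derivative is enough to make a family $af$ monotone.

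Much less is known when the orders on the two sides of the turning point are different. The model families are
\begin{equation}\label{add}
f_a(x)=\begin{cases} a-|x|^\alpha, & x\leq0,\\ a-x^\beta, & x\geq0,\end{cases}
\qquad a\in\R,
\end{equation}
and
\begin{equation}\label{mult}
f_a(x)=\begin{cases} a(1-|x|^\alpha)-1, & -1\leq x\leq0,\\ a(1-x^\beta)-1, & 0\leq x\leq1,\end{cases}
\qquad 0<a\leq2,
\end{equation}
with $\alpha,\beta\geq1$. For \eqref{add}, Theorem A.1 in \cite{LSS} gives positive transversality at critical cycles with at most $M$ points on the orientation reversing branch, provided that $\alpha$ and $\beta$ exceed a bound depending on $M$. Kozlovski and van Strien observed monotonicity numerically in \eqref{mult} with $\alpha=1<\beta$, and listed the monotonicity of \eqref{mult} among their open questions \cite[Section 1]{KS}. They also showed that the usual real bounds fail for these maps.

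Our purpose is to prove that the kneading invariant and the entropy are monotone in both families, for all real exponents. We shall obtain this from a criterion that applies to a concave unimodal map whenever the Schwarzian derivative $s$ of each inverse branch, as a function of the distance $y$ to the critical value, is nonincreasing while $y^4s(y)$ is nondecreasing. A power law has $s=\mathrm{const}/y^2$ and lies in the middle of this range. No relation between the two branches is needed. We do not settle the question, discussed in \cite{vS}, of whether $af$ is monotone for every symmetric $f$ with negative Schwarzian.

The proof follows the velocity of a backward orbit as the parameter moves, together with the first derivative of that velocity. The hypothesis on $s$ makes a certain inequality between two such jets invariant under pull-back. From it we deduce that the preimages of a fixed neighborhood of the turning point shrink as the parameter grows, and adding up their lengths then forces the sign of the transversality sum.

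The paper is organized as follows. The rest of the Introduction recalls the facts we need from kneading theory. Section 2 contains the estimates on the Schwarzian derivative, and Section 3 the invariant inequality. In Section 4 we state the main result, reduce it to a statement about a single map, and derive the corollaries. That statement is proved in Sections 5, 6 and 7.

\smallskip

A continuous map $f$ of an interval is {\it unimodal} if it is strictly increasing to the left of a point $c$ and strictly decreasing to the right. We consider two kinds of families.

\smallskip
\noindent{\it Additive:} $f:\R\to\R$, $c=0$, $f(0)=0$, $f(\pm\infty)=-\infty$, and $f_a=f+a$ for $a\in\R$.

\smallskip
\noindent{\it Multiplicative:} $f:[0,1]\to[0,1]$, $f(0)=f(1)=0$, $f(c)=1$, and $f_a=af$ for $0<a\leq1$.

\smallskip
\noindent In the first case the entropy $h(f_a)$ is that of the extension to $[-\infty,\infty]$. The {\it kneading invariant} of a unimodal map is the sequence $\Kn(f)=(\theta_1,\theta_2,\dots)$ given by
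$$
\theta_k=-\prod_{j=1}^k\sgn\bigl(c-f^j(c)\bigr)\in\{-1,0,1\},
$$
and such sequences are ordered lexicographically. The following is a basic fact of kneading theory \cite{MT}, \cite[Chapter II]{MS}.

\begin{thma}
If $f,g$ are unimodal self-maps of compact intervals and $\Kn(f)\leq\Kn(g)$, then $h(f)\leq h(g)$.
\end{thma}

A family is {\it positively transversal} if, whenever $c$ has least period $n$ under $f_a$,
\begin{equation}\label{trans}
\frac{\partial_a f_a^n(c)}{Df_a^{n-1}(f_a(c))}>0.
\end{equation}
The use of this inequality goes back to Tsujii \cite{Ts}. We recall why it suffices.

\begin{lemma}\label{kneading}
In a positively transversal family, $\Kn(f_a)$ and $h(f_a)$ are nondecreasing, and a kneading invariant with a zero entry occurs for at most one parameter.
\end{lemma}

\begin{proof}
Let $\Kn_N(a)$ consist of the first $N$ entries of $\Kn(f_a)$. If $\Kn_N(a_0)$ has no zero entry, then $\Kn_N$ is constant near $a_0$. If its first zero is $\theta_n$, then $c$ has period $n$. The earlier entries are constant near $a_0$, and \eqref{trans} gives $\theta_n=\sgn(a-a_0)$ there. Thus every $a_0$ has a neighborhood in which $\Kn_N\leq\Kn_N(a_0)$ to the left and $\Kn_N\geq\Kn_N(a_0)$ to the right, strictly so in the second case. A function on an interval with this property is nondecreasing. The assertions follow, the one on entropy by Theorem A.
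\end{proof}

\section{Schwarzian Derivative and Admissible Maps}

In this section we collect the properties of the Schwarzian derivative
$$
\Sch G=\left(\frac{G''}{G'}\right)'-\frac12\left(\frac{G''}{G'}\right)^2
$$
that will be needed. Here $G$ is a real function of class $C^3$ with $G'\neq0$. The Schwarzian vanishes identically just for M\"obius transformations, and
$$
\Sch(G\circ H)=(\Sch G\circ H)(H')^2+\Sch H .
$$
The functions $|G'|^{-1/2}$ and $(G-q)|G'|^{-1/2}$, $q\in\R$, are solutions of
\begin{equation}\label{sturm}
w''+\tfrac12(\Sch G)\,w=0 .
\end{equation}
A sign for $\Sch G$ therefore makes their absolute values convex or concave between zeros. This device is familiar from injectivity criteria \cite{Ne}, \cite[Sections 5 and 7]{Ch}, and in dynamics it gives the minimum and Koebe principles \cite{Si}, \cite{MS}. We use it in the following form.

\begin{lemma}\label{koebe}
{\rm(i)} If $\Sch G\leq0$ on $[x,y]$, then
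$$
\frac1{y-x}+\frac{G''(y)}{2G'(y)}\leq\frac{G'(y)}{G(y)-G(x)} .
$$
If $\Sch G\geq0$ the reverse inequality holds.

\noindent{\rm(ii)} If $\Sch g\geq0$ on a bounded open interval $I$, then for $z,z'\in I$
$$
|g'(z')|\geq\left(\frac{\dist(z,\partial I)}{|I|}\right)^2|g'(z)| .
$$
\end{lemma}

\begin{proof}
In (i), the function $w=|G-G(x)|\,|G'|^{-1/2}$ vanishes at $x$ and is convex, so $w'(y)/w(y)\geq1/(y-x)$. It is concave if $\Sch G\geq0$. In (ii), $w=|g'|^{-1/2}$ is positive and concave, so $w(z)\geq w(z')\dist(z,\partial I)/|I|$.
\end{proof}

\begin{defn}
A $C^3$ function $\psi$ on an interval $(0,R)$, $R\leq\infty$, is {\it admissible} if $\psi(0+)=0$, $\psi'>0$, $\psi''\leq0$, and $s=\Sch\psi$ satisfies
\begin{equation}\label{adm}
s(y)\leq s(x)\leq (y/x)^4\,s(y),\qquad 0<x<y<R.
\end{equation}
A unimodal map $f$ is {\it admissible} if the positive functions $\psi_1,\psi_2$ defined by
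$$
f\bigl(c+\psi_1(y)\bigr)=f\bigl(c-\psi_2(y)\bigr)=f(c)-y
$$
are admissible and are not both M\"obius transformations. Here $R=\infty$ in the additive case and $R=1$ in the multiplicative case.
\end{defn}

By \eqref{adm}, either $s\equiv0$ or $s>0$ everywhere. We write
$$
\omega=-\psi''/\psi'\geq0 .
$$
Then $\omega>0$ everywhere unless $\psi$ is linear. Indeed, $(\psi')^{-1/2}$ is concave and nondecreasing, so it is constant to the right of any zero of $\omega$; in that case $s\equiv0$ and $\psi$ is linear. Letting $x\to0$ in Lemma \ref{koebe}(i) gives
\begin{equation}\label{omega}
\frac{\psi'(y)}{\psi(y)}+\frac{\omega(y)}2\leq\frac1y,
\qquad\text{and in particular}\quad \omega(y)<\frac2y .
\end{equation}
The full strength of \eqref{adm} is used only in the next lemma.

\begin{lemma}\label{twopoint}
Let $\psi$ be admissible, let $0<x<y<R$ and $d=y-x$, and put
$$
A=1-d\left(\frac{\psi'(x)}{\psi(y)-\psi(x)}-\frac{\omega(x)}2\right),\quad
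B=1-d\left(\frac{\psi'(y)}{\psi(y)-\psi(x)}+\frac{\omega(y)}2\right).
$$
Then there is $\lambda\in[0,1]$ such that
$$
0\leq\frac{A-\lambda}{d}\leq\frac\lambda x,\qquad 0\leq\frac{\lambda-B}{d}\leq\frac\lambda y .
$$
\end{lemma}

\begin{proof}
Let
$$
W(x,y)=\frac{\psi(y)-\psi(x)}{\sqrt{\psi'(x)\psi'(y)}},\qquad \Delta(x,y)=\log\frac{y-x}{W(x,y)} .
$$
Differentiation gives $A=-d\,\Delta_x$ and $B=d\,\Delta_y$. The functions $w(z)=W(x,z)$ and $\tilde w(z)=W(z,y)$ solve \eqref{sturm} for $\psi$ and are positive on $(x,y)$. They satisfy $w(x)=\tilde w(y)=0$, $w'(x)=1$ and $\tilde w'(y)=-1$. The differential of $w'\tilde w'+\frac12sw\tilde w$ is $\frac12w\tilde w\,ds$, so that
$$
\Delta_x+\Delta_y=-\frac{\tilde w'(x)+w'(y)}{W(x,y)}=\frac1{2W(x,y)}\int_x^yw\tilde w\,ds ,
$$
with a Stieltjes integral on the right. Since $s$ is nonincreasing, $B\leq A$.

The same identity holds for the increasing function $\zeta\mapsto\psi(-1/\zeta)$. Its Schwarzian at $\zeta=-1/z$ is $z^4s(z)$, which is nondecreasing, and its function $\Delta$ takes the value $\Delta(x,y)$ at $(-1/x,-1/y)$. Hence $x^2\Delta_x+y^2\Delta_y\geq0$, that is, $x^2A\leq y^2B$.

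Lemma \ref{koebe}(i) gives $B\geq0$, and $B\leq1$ because $\omega\geq0$. By \eqref{omega}, $A\leq1+d/x=y/x$. It follows that $\lambda=\max\{B,Ax/y\}$ lies in $[0,1]$ and satisfies
$$
\lambda\leq A\leq\lambda y/x,\qquad \lambda x/y\leq B\leq\lambda .
$$
These are the required inequalities.
\end{proof}

\section{Jets of Vector Fields}

Let $\psi_1,\psi_2$ be admissible functions, with corresponding $\omega_1,\omega_2$. Fix $t\in\R$ and $\kappa\geq0$, and set
\begin{equation}\label{branches}
g_1=t-\psi_1,\qquad g_2=t+\psi_2,\qquad v(y)=1-\kappa y .
\end{equation}

A {\it jet} at a point $y>0$ is a pair $(T,K)$ of real numbers, to be thought of as $(V(y),-V'(y))$ for a vector field $V$. We associate to it the affine function
$$
\Xi(z)=T+\tfrac12K(y-z).
$$
The {\it pull-back} of the jet by $g_i$ is the jet at $g_i(y)$ given by
\begin{equation}\label{pull}
\widetilde T=v(g_i(y))+g_i'(y)\,T,\qquad \widetilde K=\kappa+K+\omega_i(y)\,T .
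\end{equation}

\begin{defn}
A jet at $y$ is {\it positive} if $K\geq0$ and $\Xi(0)\geq0$, or equivalently, if
\begin{equation}\label{positive}
\tfrac12K+\mu T\geq0\qquad\text{for all } \mu\in[0,1/y].
\end{equation}
Two jets at points $x<y$ are {\it ordered} if $\Xi_x(y)\leq\Xi_y(x)$, or equivalently, if
$$
\Psi=\frac{K_x+K_y}2+\frac{T_y-T_x}{y-x}\geq0 .
$$
\end{defn}

The expression $\Psi$ is symmetric in the two jets.

\begin{lemma}\label{onejet}
A positive jet satisfies $K+\omega_i(y)T\geq0$, with equality only if $K=0$ and $\omega_i(y)T=0$.
\end{lemma}

\begin{proof}
This is clear if $T\geq0$. If $T<0$, then $K+\omega_iT>K+2T/y\geq0$ by \eqref{omega}.
\end{proof}

\begin{lemma}\label{twojets}
Suppose that two jets at distinct points are positive and ordered. If each is pulled back by one of $g_1,g_2$, then the resulting jets are ordered.
\end{lemma}

\begin{proof}
Suppose first that the same branch is used, and let the points be $x<y$. The terms coming from $v$ and $\kappa$ cancel in $\widetilde\Psi$. With the notation of Lemma \ref{twopoint} we find
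\begin{align*}
\widetilde\Psi&=\Psi+\frac{AT_x-BT_y}{d}\\
&=(1-\lambda)\Psi+\left(\frac\lambda2K_x+\frac{A-\lambda}dT_x\right)+\left(\frac\lambda2K_y+\frac{\lambda-B}dT_y\right).
\end{align*}
All three terms are nonnegative, the last two by \eqref{positive}.

Suppose now that the new points are $p=g_1(x)<t<q=g_2(y)$, with $x,y$ in either order. Since $q-p\geq\psi_2(y)$, Lemma \ref{onejet}, \eqref{omega} and \eqref{positive} give
\begin{align*}
\Xi_q(p)-v\left(\tfrac{p+q}2\right)&=\psi_2'(y)T_y+\tfrac12\bigl(K_y+\omega_2(y)T_y\bigr)(q-p)\\
&\geq\psi_2(y)\left[\frac{K_y}2+\left(\frac{\psi_2'(y)}{\psi_2(y)}+\frac{\omega_2(y)}2\right)T_y\right]\geq0 .
\end{align*}
In the same way,
$$
v\left(\tfrac{p+q}2\right)-\Xi_p(q)=\psi_1'(x)T_x+\tfrac12\bigl(K_x+\omega_1(x)T_x\bigr)(q-p)\geq0 .
$$
Hence $\Xi_p(q)\leq\Xi_q(p)$.
\end{proof}

The pull-back of a positive jet need not be positive. In Section 6, positivity will be recovered from the dynamics.

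\section{Monotone Families}

We now state the main result.

\begin{thm}\label{main}
Let $f$ be an admissible unimodal map, and let $f_a$ be the additive or the multiplicative family. In the additive case assume that $f(x)$ is not identically $-x$ for $x\geq0$. Then the family is positively transversal. Consequently $\Kn(f_a)$ and $h(f_a)$ are nondecreasing in $a$, and no two parameters with a periodic turning point have the same kneading invariant.
\end{thm}

In the excluded case the turning point has period two for every $a>0$. Then $\Kn(f_a)$ is constant for $a<0$ and for $a>0$, with $\theta_1=\sgn a$, so it is still nondecreasing.

The proof will be carried out in a coordinate that measures the distance to the critical value. We say that $F:[0,L]\to[0,L]$ is a {\it normalized map} if

\smallskip
\noindent(a) $F$ is continuous, $F(0)=L$, $F(L)<L$, and $F(t)=0$ for some $t\in(0,L)$;

\noindent(b) the restrictions of $F$ to $[0,t)$ and $(t,L]$ are inverted by the maps $g_1$ and $g_2$ in \eqref{branches}, where $\psi_1,\psi_2$ are admissible on some $(0,R)$ with $R>L$ and are not both M\"obius;

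\noindent(c) the point $0$ is periodic.

\smallskip
\noindent The least period $n$ of $0$ is then at least 3. With $v$ as in \eqref{branches}, let $V_0=0$ and
$$
V_k(y)=\sum_{j=0}^{k-1}\frac{v(F^j(y))}{DF^j(y)} .
$$
This function is of class $C^2$ near any $y$ for which $F(y),\dots,F^{k-1}(y)$ are nonzero, and
\begin{equation}\label{cocycle}
V_{m+k}=V_m+\frac{V_k\circ F^m}{DF^m} .
\end{equation}
Taking $m=1$, we see that the jet of $V_{k+1}$ at $y$ is the pull-back of the jet of $V_k$ at $F(y)$.

\begin{thm}\label{key}
Let $F$ be a normalized map, and let $0\leq\kappa<1/L$. Then $V_n(0)>0$.
\end{thm}

This will be proved in Section 7. We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ have least period $n$ under $f_a$. In the additive case put $y=a-x$ and $\kappa=0$. In the multiplicative case put $y=1-x/a$ and $\kappa=1$, and replace $\psi_i$ by $\psi_i/a$, which is again admissible. In the coordinate $y$ the map $f_a$ becomes a map $F\geq0$ with turning point $t$, critical value $0$ and inverse branches $g_1,g_2$. The derivative $\partial_af_a(x)$ equals $v$ evaluated at the coordinate of $f_a(x)$. The chain rule therefore shows that the left side of \eqref{trans} is $V_n(0)$.

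If $n=1$, then $V_1(0)=1$. Let $n\geq2$. Then $t>0$, since otherwise $F$ would be increasing for $y\geq0$. If $n=2$, then $\psi_1(t)=t$ and
$$
V_2(0)=1-v(t)\psi_1'(t).
$$
By concavity $\psi_1'(t)\leq1$, with equality only if $\psi_1(y)\equiv y$. Also $v(t)\leq1$, with equality only in the additive case. Hence $V_2(0)>0$.

Let $n\geq3$ and $L=F(0)$. Then $L>t$, for otherwise $F$ would map $[0,t]$ monotonically into itself. Also $F(L)<L$, for otherwise the orbit of $L$ would never go below $L$. In the multiplicative case $L<1$, because $y=1$ is fixed. Thus $F$ restricts to a normalized map of $[0,L]$, and Theorem \ref{key} applies. The remaining assertions follow from Lemma \ref{kneading}.
\end{proof}

We draw two corollaries. The first concerns the families in the Introduction.

\begin{cor}\label{power}
For all real $\alpha,\beta\geq1$, the kneading invariant and the entropy are nondecreasing in $a$ in the families \eqref{add} and \eqref{mult}. The family \eqref{add} is positively transversal if $\beta>1$, and \eqref{mult} is positively transversal if $\max\{\alpha,\beta\}>1$.
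\end{cor}

\begin{proof}
For $0<p\leq1$ the function $y^p$ has Schwarzian $(1-p^2)/(2y^2)$, so it and its positive multiples are admissible. The substitution $x\mapsto(x+1)/2$ turns \eqref{mult} into a multiplicative family with parameter $a/2$. Theorem \ref{main} now applies, with two exceptions. One is \eqref{add} with $\beta=1$, which was dealt with after the statement of the theorem. The other is \eqref{mult} with $\alpha=\beta=1$. This is the tent family, whose monotonicity is classical \cite{MT}.
\end{proof}

The second shows that monotonicity survives independent, non-analytic perturbations of the two branches.

\begin{cor}
Given $p_1,p_2\in(0,1)$ there is $\varepsilon>0$ with the following property. Suppose that the unimodal map $f$ has
$$
\psi_i(y)=y^{p_i}\exp\eta_i(\log y),\qquad i=1,2,
$$
where $\eta_i\in C^4$ and the derivatives of $\eta_i$ of orders one to four are bounded by $\varepsilon$. Then the conclusions of Theorem \ref{main} hold.
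\end{cor}

\begin{proof}
Put $u(\xi)=p_i\xi+\eta_i(\xi)$ with $\xi=\log y$. Then
$$
\frac{y\psi_i'}{\psi_i}=u',\qquad \frac{y^2\psi_i''}{\psi_i}=u''+(u')^2-u',\qquad y^2s=\frac{1-(u')^2}2+\Sch u .
$$
For small $\varepsilon$ we get $\psi_i'>0$, $\psi_i''<0$, $s>0$ and $ys'/s=-2+O(\varepsilon)$. Condition \eqref{adm} only requires $-4\leq ys'/s\leq0$.
\end{proof}

\begin{rem}
Further examples are obtained by composition. If $\psi$ and $\chi$ are admissible, then so is $\chi\circ\psi$ where it is defined. This follows from the chain rule for $\Sch$, because $\psi'$ is nonincreasing and $y^2\psi'/\psi^2$ is nondecreasing by \eqref{omega}. The function $\arccos(1-y)$, which arises from $f(x)=\sin\pi x$, is admissible on $(0,1)$, since its Schwarzian is $(3-2y+y^2)/\bigl(2y^2(2-y)^2\bigr)$.
\end{rem}

\section{Repelling Cycles and Escape}

In the remainder of the paper $F$ is a normalized map, and $P$ denotes the orbit of $0$. It contains $0$, $t$ and $L$. We have $\Sch F\leq0$ away from $t$, and on each branch $\Sch F$ is either identically zero or strictly negative, the latter for at least one branch. By convexity, $F(y)<y$ on $[t,L]$.

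The lemmas in this section are versions of well known results of Singer and Misiurewicz; see \cite{Si} and \cite[Chapters II and III]{MS}. We include proofs because $F$ may have a corner at $t$, in which case $P$ need not be attracting.

\begin{lemma}\label{singer}
{\rm(i)} Every periodic point outside $P$ has a multiplier of modulus greater than one.

\noindent{\rm(ii)} If $F^m$, $m\geq1$, maps a nondegenerate compact interval $I$ monotonically into itself, then an endpoint of $I$ belongs to $P$ and is fixed by $F^{2m}$.
\end{lemma}

\begin{proof}
(i) Suppose that $p\notin P$ has period $m$ and that $H=F^{2m}$ satisfies $0<H'(p)\leq1$. The function $(H')^{-1/2}$ is convex inside the maximal interval of monotonicity of $H$ containing $p$. Hence $H'\leq1$ between $p$ and one of the endpoints $e$ of that interval, and $H$ maps the interval $I$ with endpoints $p,e$ into itself. The orbit of $e$ falls into $P$ and so is finite. As $H$ is strictly increasing on $I$, this forces $H(e)=e$. Thus $e\in P$ and $H$ is the identity on $I$.

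Then $\Sch H=0$ inside $I$, so all the images of $I$ lie in the domain of a M\"obius branch, of which there is at most one. It cannot be the branch on $[t,L]$, where $F(y)<y$. Therefore $P\subset[0,t]$, which is false.

(ii) The increasing map $H=F^{2m}$ of $I$ into itself cannot have $H'>1$ at all its fixed points. By (i), one of them lies in $P$. Its orbit passes through $t$, so $H$ is not monotone on any two-sided neighborhood of it. It is therefore an endpoint.
\end{proof}

\begin{lemma}\label{small}
There are arbitrarily small $r>0$ for which either $F^n(r)<r$ or the orbit of $r$ contains $0$.
\end{lemma}

\begin{proof}
Let $G=F^n$, and suppose that no $r\in(0,\varepsilon]$ has either property. Then $G(y)\geq y$ on $[0,\varepsilon]$, and all iterates of $F$ are injective there. By Lemma \ref{singer}(i) we may assume that $G(\varepsilon)>\varepsilon$. The sequence $G^k(\varepsilon)$ then increases strictly to a fixed point $q$ of $G$, and $q\in P$ by the same lemma. If $F^j(q)=0$, the $G$-orbit of $F^j(\varepsilon)$ consists of positive numbers tending to $0$. This contradicts $G(y)\geq y$.
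\end{proof}

For $r>0$ let
$$
E_k(r)=\{y\in[0,L]:F^j(y)\geq r\ \text{ for }0\leq j\leq k\}.
$$

\begin{lemma}\label{escape}
For each $r>0$ there are $C>0$ and $\vartheta\in(0,1)$ such that, for all $k$, we have $|E_k(r)|\leq C\vartheta^k$, and $|DF^k|^{-1}\leq C\vartheta^k$ at all but finitely many points of $E_k(r)$.
\end{lemma}

\begin{proof}
Decreasing $r$ enlarges $E_k=E_k(r)$, so by Lemma \ref{small} we may assume that the orbit of $r$ enters $[0,r)$. Let $Q_0$ be the part of that orbit before its first entry, and let $Q=\bigcup_{j=0}^nF^{-j}(Q_0)$. The compact set $E_n$ is at a distance $\delta>0$ from $P$, and its boundary lies in the finite set $Q$. Let $\mathcal I$ be the finite family of components of $E_n\setminus Q$. Since $F(Q\cap E_n)\subset Q$, the image of a member of $\mathcal I$ contains every member that it meets.

It follows that, up to finitely many points, $E_{n+k}$ is a disjoint union of intervals $Z$, each mapped by $F^k$ diffeomorphically onto some $I\in\mathcal I$. The inverse map extends, with nonnegative Schwarzian, to the component of $[0,L]\setminus P$ containing $I$. By Lemma \ref{koebe}(ii), the ratio of any two values of $|DF^k|$ on $Z$ is at most $D=(L/\delta)^2$.

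No $I\in\mathcal I$ is contained in $E=\bigcap_kE_k$. Otherwise every image of $I$ would contain a member of $\mathcal I$, so two images $F^i(I)$ and $F^{i+m}(I)$ would meet. The closure of $\bigcup_jF^{i+jm}(I)$ would be an interval in $E$ mapped monotonically into itself by $F^m$, contrary to Lemma \ref{singer}(ii).

Hence there are $N$ and $\eta>0$ with $|I\setminus E_{n+N}|\geq\eta|I|$ for all $I\in\mathcal I$. Pulling back gives
$$
|E_{n+k+N}|\leq(1-\eta/D)\,|E_{n+k}|,
$$
which proves the first estimate. For the second, $|DF^k|\geq|I|/(D|E_{n+k}|)$ on $Z$, and in each of the remaining $n$ steps $|F'|$ is bounded below by its minimum on $\{F\geq r\}$.
\end{proof}

\section{Descending Orbits}

Let $\mathcal D$ be the set of $y\in(0,L]$ whose orbit goes below $y$. For $y\in\mathcal D$ put
$$
m(y)=\min\{m:F^m(y)<y\},\qquad \tau(y)=V_{m(y)}(y).
$$
For $0<j<m(y)$ we have $F^j(y)>y$, since equality would keep the orbit from ever going below $y$. Thus $\mathcal D$ is open in $[0,L]$, the function $m$ is locally constant, and $\tau$ is continuous.

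We call an orbit segment $y_j=F^j(y_0)$, $0\leq j\leq N$, {\it descending} if $y_j>y_N>0$ for all $j<N$. Its points are distinct, and $y_j\in\mathcal D$ for $j<N$. We attach to $y_j$ the jet
\begin{equation}\label{jets}
(T_j,K_j)=\bigl(V_{N-j}(y_j),\,-V_{N-j}'(y_j)\bigr),
\end{equation}
with affine function $\Xi_j$. The last jet is zero, and each of the others is the pull-back of the next one. The following lemma is the central step of the proof.

\begin{lemma}\label{cone}
Let $y_0,\dots,y_N$ be a descending segment with $\tau(y_j)\geq0$ for all $j<N$. Then $K_j\geq0$ and $\Xi_j(y_N)\geq0$ for all $j$, and any two of the jets are ordered. In particular, all the jets are positive.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Write $\rho=y_N$. By induction the assertions hold for $y_1,\dots,y_N$. Lemma \ref{onejet} gives $K_0\geq0$. For $0<j<N$, Lemma \ref{twojets} applied at $y_1$ and $y_{j+1}$ shows that the jets at $y_0$ and $y_j$ are ordered. The jets at $y_0$ and $y_N$ are ordered exactly when $\Xi_0(\rho)\geq0$, so this inequality is all that remains to be proved.

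Suppose that $\Xi_0(\rho)<0$. Then $T_0<0$. Let $m=m(y_0)$. If $m=N$, then $T_0=\tau(y_0)\geq0$, so we must have $m<N$. Put $G=F^m$, and evaluate its derivatives at $y_0$. By \eqref{cocycle},
$$
T_0=\tau(y_0)+\frac{T_m}{G'},\qquad K_0=-V_m'(y_0)+K_m+\frac{G''}{(G')^2}\,T_m .
$$
In particular $T_m/G'<0$. The induction hypothesis for the descending segment $y_0,\dots,y_m$ gives $-V_m'(y_0)\geq0$. Therefore
\begin{equation}\label{split}
\frac{\Xi_0(\rho)}{y_0-\rho}=\frac{T_0}{y_0-\rho}+\frac{K_0}2
\geq\frac{K_m}2+\frac{T_m}{G'}\left(\frac1{y_0-\rho}+\frac{G''}{2G'}\right).
\end{equation}

Let $b$ be the least point such that $F^i\geq\rho$ on $[b,y_0]$ for all $0\leq i\leq m$. Then $\rho\leq b<y_0$, the map $G$ is a diffeomorphism on $[b,y_0]$, and $F^i(b)=\rho$ for some $0\leq i\leq m$. Let $z=G(b)\geq\rho$. We claim that
\begin{equation}\label{far}
z=\rho\quad\text{or}\quad z\geq y_0 .
\end{equation}
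If not, then $i<m$, and so $y_i\geq y_0$. The iterate $F^{m-i}$ maps $[\rho,y_i]=F^i([b,y_0])$ monotonically onto the interval with endpoints $z$ and $y_m$, both of which lie in $(\rho,y_0)$. This contradicts Lemma \ref{singer}(ii) and proves \eqref{far}.

By Lemma \ref{koebe}(i),
$$
\frac1{y_0-\rho}+\frac{G''}{2G'}\leq\frac1{y_0-b}+\frac{G''}{2G'}\leq\frac{G'}{y_m-z} .
$$
We multiply by $T_m/G'<0$ and substitute in \eqref{split} to obtain
\begin{equation}\label{contra}
0>\frac{\Xi_0(\rho)}{y_0-\rho}\geq\frac{K_m}2+\frac{T_m}{y_m-z}=\frac{\Xi_m(z)}{y_m-z} .
\end{equation}
If $z=\rho$, the right side is nonnegative by induction. If $z\geq y_0$, we use the fact that $\Xi_m$ and $\Xi_0$ are nonincreasing and that the jets at $y_m<y_0$ are ordered:
$$
\Xi_m(z)\leq\Xi_m(y_0)\leq\Xi_0(y_m)\leq\Xi_0(\rho)<0 .
$$
Since $y_m-z<0$, the right side of \eqref{contra} is now positive. Either case is a contradiction.
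\end{proof}

\section{Positive Transversality}

The purpose of this section is to remove the hypothesis on $\tau$ from Lemma \ref{cone}, and then to pass to the critical orbit. The inequality $K_0\geq0$ expresses that the preimages of a fixed interval $[0,r)$ shrink as the parameter grows. The identity \eqref{gaps} below adds up these changes of length.

\begin{lemma}\label{tau}
We have $\tau\geq0$ on $\mathcal D$.
\end{lemma}

\begin{proof}
Suppose that the open set $\Omega=\{\tau<0\}$ is nonempty. Let $r_*=\sup\Omega$ and $r_0=r_*/2$. Near $t$, and to the right of $t$, we have $F(y)<y$ and hence $\tau=v>0$. Thus $r_*<t$.

Let $e_r(y)$ be the first time at which the orbit of $y$ enters $[0,r)$. By Lemma \ref{escape}, $e_{r_0}$ is integrable, and the functions $V_k$ are bounded on $E_{k-1}(r_0)$ uniformly in $k$, outside a countable set. Iterating \eqref{pull} gives
$$
-V_k'(y)=k\kappa+\sum_{j=1}^{k-1}\omega(F^j(y))\,V_{k-j}(F^j(y)),
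$$
where each $\omega$ stands for $\omega_1$ or $\omega_2$. By \eqref{omega} there is therefore a constant $C$ such that, for almost every $y$,
\begin{equation}\label{dominate}
|V_k'(y)|\leq C\,e_{r_0}(y)\qquad\text{whenever } k\leq e_{r_0}(y).
\end{equation}

For $r\in(r_0,r_*)$ and $j\geq1$, let $B_j(r)$ be the finite set of $b\in(r,t)$ with $F^j(b)=r$ and $F^i(b)>r$ for $i<j$. Put
$$
\sigma_j(r)=\sum_{b\in B_j(r)}\frac1{|DF^j(b)|},\qquad \sigma(r)=\sum_{j\geq1}\sigma_j(r).
$$
The change of variables $r=F^j(b)$ shows that $\int_{r_0}^{r_*}\sigma_j(r)\,dr\leq|E_j(r_0)|$. Hence $\sigma(r)<\infty$ for almost every $r$.

Fix $r\in\Omega\cap(r_0,r_*)$ with $\sigma(r)<\infty$, and for $N\geq m(r)$ consider
$$
U_N(y)=V_{\min\{e_r(y),N\}}(y),\qquad r\leq y\leq t .
$$
This function equals $V_{m(r)}$ near $r$ and $v$ near $t$. It is piecewise $C^1$, with jumps only at the points of $B_j(r)$, $j<N$. At such a point $b$, we have $e_r=j$ on the side where $F^j<r$, and $e_r=j+m(r)$ on the other side. The latter is the right side precisely when $DF^j(b)>0$. By \eqref{cocycle}, the jump from left to right is in both cases
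$$
\frac{V_{\min\{m(r),N-j\}}(r)}{|DF^j(b)|} .
$$
It follows that
$$
v(t)-\tau(r)=\int_r^tU_N'(y)\,dy+\sum_{j=1}^{N-1}\sigma_j(r)\,V_{\min\{m(r),N-j\}}(r).
$$
We let $N\to\infty$ and use \eqref{dominate}. With $K_r(y)=-V_{e_r(y)}'(y)$, the result is
\begin{equation}\label{gaps}
\bigl(1+\sigma(r)\bigr)\tau(r)=v(t)+\int_r^tK_r(y)\,dy .
\end{equation}

For almost every $y\in(r_*,t)$, the orbit of $y$ stays strictly above $r_*$ until it lands in $(0,r_*)$. This part of the orbit is a descending segment, and it satisfies the hypothesis of Lemma \ref{cone} by the definition of $r_*$. Once $r$ is above the landing point, $e_r(y)$ is the length of this segment, and so $K_r(y)\geq0$. By \eqref{dominate} and Fatou's lemma,
$$
\liminf_{r\uparrow r_*}\int_r^tK_r(y)\,dy\geq0 .
$$
Since $\Omega$ is open, it contains points $r$ arbitrarily close to $r_*$ with $\sigma(r)<\infty$. As $v(t)>0$, \eqref{gaps} gives $\tau(r)>0$ for those close enough to $r_*$, a contradiction.
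\end{proof}

With this we can complete the proof.

\begin{proof}[Proof of Theorem \ref{key}]
By Lemmas \ref{cone} and \ref{tau}, the jets of every descending segment are positive. Let $y_j=F^j(0)$, and define $(T_j,K_j)$ for $0\leq j\leq n-1$ by \eqref{jets} with $N=n$. Every point slightly to the left of $y_1=L$ starts a descending segment of length $n-1$. By continuity, the jets at $y_1,\dots,y_{n-1}$ are positive. Lemma \ref{onejet} then gives $K_0\geq0$.

Suppose that $T_0=V_n(0)\leq0$. We claim that $K_0>0$. If $K_0=0$, then Lemma \ref{onejet} gives $\kappa=0$, $K_1=0$ and $\omega_1(L)T_1=0$. Since $T_0=1-\psi_1'(L)T_1$, we have $T_1\neq0$. Hence $\psi_1$ is linear, with slope $t/L$, and $\psi_2$ is not. From $K_1=0$ and the same lemma we get $\omega_2(y_2)T_2=0$. Thus $T_2=0$, $T_1=1$ and $T_0=1-t/L>0$, contrary to assumption. This proves the claim.

There are therefore $\gamma,\varepsilon>0$ such that
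\begin{equation}\label{neg}
V_n(y)\leq-\gamma y,\qquad 0\leq y\leq\varepsilon .
\end{equation}
We take $\varepsilon$ so small that $G=F^n$ is strictly increasing on $[0,\varepsilon]$ and $F^j>\varepsilon$ there for $0<j<n$. If $G(y)<y$ for some $y\in(0,\varepsilon]$, then $\tau(y)=V_n(y)<0$, contrary to Lemma \ref{tau}. This already finishes the proof when $F'(t)=0$.

It remains to consider the case $G(y)\geq y$ on $[0,\varepsilon]$. Then $G$ has no fixed point in $(0,\varepsilon)$, because its multiplier would be $1$, contrary to Lemma \ref{singer}(i). By Lemma \ref{small} there is $z_0\in(0,\varepsilon)$ whose orbit reaches $0$, for the first time after $N$ steps, say. Let $g$ be the inverse of $G|_{[0,\varepsilon]}$. The points $z_k=g^k(z_0)$ decrease to $0$. For large $k$ the orbit of $z_k$ stays above $z_k$ until it reaches $0$, so that $m(z_k)=kn+N$. By \eqref{cocycle},
$$
DG^k(z_k)\,\tau(z_k)=V_N(z_0)+\sum_{i=1}^kDG^i(z_i)\,V_n(z_i).
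$$
Lemma \ref{koebe}(ii), applied to $g^i$ on $(0,\varepsilon)$, shows that
$$
z_i=\int_0^{z_0}Dg^i(z)\,dz\geq\frac{\delta}{DG^i(z_i)}
$$
with $\delta>0$ independent of $i$. By \eqref{neg}, the sum above is at most $-\gamma\delta k$. Hence $\tau(z_k)<0$ for large $k$, which again contradicts Lemma \ref{tau}. We conclude that $V_n(0)>0$.
\end{proof}

\end{document}
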